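\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}
\newtheorem{conjecture}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{On products of linear forms and the choosability of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
DeVos conjectured that every invertible matrix over $\F_p$ is $(k+2,p-k)$-choosable. We prove that it is $(k+3,p-k)$-choosable as soon as $p\ge k(k+1)$, whatever its size, and that the conjecture is asymptotically true for $k=o(p)$, see Theorem \ref{thmC}. Kahn conjectured that two copies of an invertible matrix, placed side by side, contain a maximal square submatrix with nonzero permanent. We prove that three copies suffice over every field, see Corollary \ref{corP}. Both results come from a vanishing theorem for complexes of logarithmic forms along a hyperplane arrangement, see Theorem \ref{thmV}.
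\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field and let $M$ be an invertible $n\times n$ matrix over $K$. The rows of $M$ define linear forms $\ell_1,\dots,\ell_n\in K[x_1,\dots,x_n]$, and we set
$$f=\ell_1\ell_2\cdots\ell_n.$$
The matrix $M$ is {\it $(u,v)$-choosable} if for all subsets $X_i,Y_i\subset K$ with $|X_i|\ge u$ and $|Y_i|\ge v$ there is a vector
$$x\in X_1\times\dots\times X_n \quad\text{with}\quad Mx\in Y_1\times\dots\times Y_n.$$
DeVos \cite{DV} showed that over a finite field of characteristic $2$ every invertible matrix is $(k+1,|K|-k)$-choosable. For prime fields he proposed the following statement, see also \cite[Section 1]{NP}.

\begin{conjecture}\label{conjD}
Every invertible matrix over $\F_p$ is $(k+2,p-k)$-choosable, for every $k$.
\end{conjecture}

The algebraic counterpart of the case $k=1$ is Kahn's Permanent Conjecture. It predicts that, over any field, the $n\times 2n$ matrix $(M\ M)$ has an $n\times n$ submatrix with nonzero permanent. Both conjectures grew out of the work of Alon and Tarsi \cite{AT} on nowhere-zero points of linear maps.

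The earlier results known to us are of two kinds. Some depend on $n$: Yu's bounds for the permanent rank \cite{Yu} give a nonzero permanent in about $\log_2 n$ copies of $M$. The others are uniform in $n$, but require all the lists to be nearly the whole field. Nagy and Pach \cite{NP} proved $(p-1,p-1)$-choosability for $61<p\ne79$, and $(p-k,p-k)$-choosability for $k\ge 2$ and $p>k^{Ck}$, with $C$ an absolute constant. Extensions to several matrices are in \cite{NPT}. The related Additive Basis Conjecture is the subject of the recent preprint \cite{AB}, which we do not use.

Our first result is uniform in $n$ and allows short lists.

\begin{thm}\label{thmC}
Let $p$ be a prime and let $M$ be an invertible matrix over $\F_p$, of any size. Then the following hold.
\begin{enumerate}
\item Let $1\le k\le p-2$ and write $p=r(k+1)+t$ with $0\le t\le k$. Then $M$ is
$$\big(k+2+\lceil t/r\rceil,\ p-k\big)\text{-choosable}.$$
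\item If $p\ge k(k+1)$, then $M$ is $(k+3,p-k)$-choosable.
\item $M$ is $(u,v)$-choosable whenever $u+v\ge \frac76p+2$.
\end{enumerate}
\end{thm}

Conjecture \ref{conjD} says that $u+v\ge p+2$ suffices. Claim (2) exceeds the conjectured list size by one. Claim (1) exceeds it by at most $1+o(k)$ when $k=o(p)$. We deduce Theorem \ref{thmC} from the following statement about the powers of $f$.

\begin{thm}\label{thmF}
Let $a,b$ be positive integers. Assume that $K$ has characteristic $p>0$ and
$$a\le \frac pr\le b\quad\text{for some positive integer } r,$$
or that $K$ has characteristic $0$ and $a\le b$. Then
$$f^{a-1}\notin (x_1^{b+1},\dots,x_n^{b+1}).$$
In other words, $f^{a-1}$ contains a monomial all of whose exponents are at most $b$.
\end{thm}

The case $a=2$ gives the following.

\begin{cor}\label{corP}
For every invertible $n\times n$ matrix $M$ over any field, the matrix $(M\ M\ M)$ has an $n\times n$ submatrix with nonzero permanent.
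\end{cor}

\begin{rk}\label{rk0}
We do not prove Conjecture \ref{conjD} in its exact form, nor Kahn's conjecture in characteristic $p\ge5$. In the latter, and in the former for $p\ge k(k+1)$, we fall short by one unit. Example \ref{ex2} shows where this unit is lost. The loss does not affect the question of \cite{AT}, in which $X_i=Y_i=\F_p\setminus\{0\}$ and $p\ge 5$, since these lists have at least four elements.
\end{rk}

The proof of Theorem \ref{thmF} is an induction which passes through arbitrary hyperplane arrangements, and we now state the result that it establishes. Let $V$ be an $n$-dimensional vector space over $K$, and let $\Omega_V$ be the algebra of polynomial differential forms on $V$. An {\it arrangement} is a finite family $\A=(\al_e)_{e\in E}$ of nonzero linear forms on $V$, where proportional forms are allowed. We set $\om_e=d\al_e/\al_e$ and we denote by $L(\A)$ the algebra of rational forms generated by $\Omega_V$ and the $\om_e$. Besides their usual degree, forms have a {\it weight}. A linear form and its differential have weight $1$, so $\om_e$ has weight $0$.

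For $c\in\Z^E$, let $\A(c)$ be the subfamily of the $\al_e$ with $c_e\ne0$, and set
\begin{equation}\label{eqL}
L(c)=\Big(\prod_{e\in E}\al_e^{c_e}\Big)\,L(\A(c)).
\end{equation}
This is a complex for the exterior derivative $d$. Since $\al_e\om_e=d\al_e$, we have $L(c)\subset L(c')$ whenever $c_e\ge c'_e$ for all $e$.

Suppose now that $E=E^+\sqcup E^-$. Fix a vector ${\bf a}=(a_e)_{e\in E^+}$ of nonnegative integers and an integer $b\ge1$. For $I\subset E^-$ let $c(I)\in\Z^E$ be equal to $\bf a$ on $E^+$, to $0$ on $I$, and to $-b$ on $E^-\setminus I$. The inclusions $L(c(I))\subset L(c(I\setminus\{e\}))$ form a commutative cube of complexes. We denote its total complex by
\begin{equation}\label{eqC}
C({\bf a})=\bigoplus_{I\subset E^-}L(c(I)).
\end{equation}
A $q$-form in the summand indexed by $I$ is placed in homological degree $n-q+|I|\ge0$. We write $H_i(\,\cdot\,)_m$ for the weight $m$ part of the $i$-th homology.

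\begin{thm}\label{thmV}
Assume that the forms $\al_e$, $e\in E^-$, span $V^*$. Let $\lambda>0$ be a real number such that
\begin{equation}\label{eqH1}
\lambda a_e\le 1\ \text{ for all } e\in E^+,\qquad \lambda b\ge1,
\end{equation}
and
\begin{equation}\label{eqH2}
\lambda\delta\in\Z\ \text{ for every integer $\delta$ which is zero in $K$.}
\end{equation}
Set $\beta=n-|E^-|+|E^+|-\rank E^+$, where $\rank E^+$ is the dimension of the span of the $\al_e$, $e\in E^+$. Then the following hold.
\begin{enumerate}
\item $H_i(C({\bf a}))_m=0$ when $\lambda m-i>\beta$.
\item $H_i(C({\bf 0})/C({\bf a}))_m=0$ when $\lambda m-i>\beta-1$.
\end{enumerate}
\end{thm}

Several ideas in the proof are classical. Lemma \ref{lem1} is proved by the deletion-restriction argument used for the Orlik--Solomon algebra, see \cite[Chapter 3]{OT}. Contraction with the Euler field as a homotopy is taken from \cite{Yuz}. The principle that changing the order of a pole alters the cohomology only at resonant flats goes back to Deligne, see \cite{ESV} for arrangements and \cite{Ha} for positive characteristic. Bath \cite{Ba} combined it with regularity bounds, and Dotsenko \cite{Do} has applied twisted logarithmic complexes to another problem on polynomials. In our situation resonant flats do occur. We bound their contribution by a linear function of the weight, whose slope $\lambda$ is chosen so that the function takes integer values at every resonance.

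Section 2 constructs two filtrations associated with $L(\A)$. Theorem \ref{thmV} is proved in Section 3. The other results are deduced in Section 4, which ends with two examples.

\section{Logarithmic forms and two filtrations}

A {\it flat} of an arrangement $\B$ is an intersection of some of the hyperplanes $H_e=\ker\al_e$. For a subspace $Z\subset V$, let $Z^\perp\subset V^*$ be the space of linear forms vanishing on $Z$. The forms of $\B$ lying in $Z^\perp$ give an arrangement $\B_Z$ in $V/Z$. The restrictions of the other forms give an arrangement $\B^Z$ in $Z$, in which repetitions are kept. We regard $L(\B_Z)$ as a subalgebra of $L(\B)$.

A {\it circuit} is a minimal linearly dependent subfamily. For an ordered set of indices $J=(e_0,\dots,e_s)$ we set
$$\partial\om_J=\sum_{j=0}^s(-1)^j\om_{e_0}\cdots\widehat{\om_{e_j}}\cdots\om_{e_s}=(\om_{e_1}-\om_{e_0})\cdots(\om_{e_s}-\om_{e_0}).$$
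Reordering $J$ changes only the sign. If $\mu=\sum_{e\in J}\kappa_e\al_e$ with $\kappa_e\in K$, then $d\mu-\mu\om_{e_0}=\sum_{e\in J}\kappa_e\al_e(\om_e-\om_{e_0})$. Hence for any two distinct indices $e,e_0\in J$ we have
\begin{equation}\label{eqJ}
\kappa_e\al_e\,\partial\om_J=\pm(d\mu-\mu\om_{e_0})\prod_{e'\in J\setminus\{e,e_0\}}(\om_{e'}-\om_{e_0}).
\end{equation}
Taking $\mu=0$, we see that $\partial\om_J=0$ for every circuit $J$.

\begin{lem}\label{lem1}
For any arrangement $\B$ one has the following.
\begin{enumerate}
\item $L(\B)$ is the quotient of $\Omega_V\otimes\bigwedge(\om_e)$, with the $\om_e$ regarded as free exterior variables, by the relations $\al_e\om_e=d\al_e$ and $\partial\om_J=0$, where $J$ runs through the circuits of $\B$.
\item Suppose that $\al_h$ is not proportional to any other form of $\B$, and let $\B'$ be obtained by deleting $\al_h$. Then there is an exact sequence
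$$0\to L(\B')\to L(\B)\xrightarrow{\ \res\ }L(\B^{H_h})\to0,$$
where $\res(\eta'+\om_h\eta)=\eta|_{H_h}$ for $\eta,\eta'\in L(\B')$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde L(\B)$ be the algebra with the presentation in (1). It surjects onto $L(\B)$, and we prove injectivity by induction on the number of forms. The empty case is clear. If two forms are proportional, the corresponding generators coincide, and we may delete one of them.

Otherwise choose $h$ and set $H=H_h$. By induction $L(\B')=\tilde L(\B')$ is a subalgebra of $\tilde L(\B)$. Every element of $\tilde L(\B)$ can be written as $\eta'+\om_h\eta$ with $\eta,\eta'\in L(\B')$. Suppose that such an element vanishes as a rational form. Then $d\al_h\wedge\eta=-\al_h\eta'$. Since $\eta$ and $\eta'$ have no pole along $H$, we get $\eta|_H=0$.

By the induction hypothesis for $\B^H$, a form $\eta\in L(\B')$ with $\eta|_H=0$ lies in the ideal generated by $\al_h$, $d\al_h$ and the $\partial\om_J$, with $J$ a circuit of $\B^H$. In $\tilde L(\B)$ we have $\om_h\al_h=d\al_h$ and $\om_h\,d\al_h=0$. Moreover, either $J$ or $J\cup\{h\}$ is a circuit of $\B$. Thus $\om_h\,\partial\om_J$ is either $0$ or $\pm\prod_{e\in J}\om_e$. It follows that $\om_h\eta\in L(\B')$. Our element therefore lies in $L(\B')$, and so it is zero. This proves (1).

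In the situation of (2), the same two arguments show that $\res$ is well defined and that its kernel is $L(\B')$. It is clearly surjective.
\end{proof}

We shall use the following localization twice. Let $Z$ be a flat of $\B$, and let $g_Z$ be the product of the forms of $\B$ which do not vanish on $Z$. A splitting $V\simeq V/Z\times Z$ gives
\begin{equation}\label{eqLoc}
L(\B)[1/g_Z]=\big(L(\B_Z)\otimes\Omega_Z\big)[1/g_Z].
\end{equation}
Note that $g_Z$ vanishes on every flat of $\B$ which does not contain $Z$.

Let $W_s(\B)\subset L(\B)$ be the $\Omega_V$-submodule generated by the products of at most $s$ forms $\om_e$, with $W_{-1}(\B)=0$. For a subspace $Z$ of codimension $s$, let $O_Z(\B)$ be the $K$-span of the products of $s$ forms $\om_e$ coming from $\B_Z$. This space is zero unless $Z$ is a flat of $\B$.

\begin{lem}\label{lem2}
The maps $\nu\otimes\eta|_Z\mapsto\nu\eta$, for $\eta\in\Omega_V$, give an isomorphism
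$$\bigoplus_{\codim Z=s}O_Z(\B)\otimes\Omega_Z\ \simeq\ W_s(\B)/W_{s-1}(\B).$$
\end{lem}

\begin{proof}
A product $\om_{e_1}\cdots\om_{e_s}$ is nonzero only if the $\al_{e_j}$ form a basis of $Z^\perp$ for some flat $Z$. Its products with $\al_{e_j}$ and $d\al_{e_j}$ lie in $W_{s-1}(\B)$. So the map is well defined and surjective.

Fix a flat $Z$ of codimension $s$ and invert $g_Z$. This kills the other summands, and it kills no nonzero element of the summand indexed by $Z$. Under \eqref{eqLoc}, the submodule $W_{s-1}(\B)$ becomes the localization of $W_{s-1}(\B_Z)\otimes\Omega_Z$. The elements of weight $0$ in $W_{s-1}(\B_Z)$ have degree less than $s$. Hence $O_Z(\B)$ injects into $L(\B_Z)/W_{s-1}(\B_Z)$. Since localization is exact, the $Z$-component of any element of the kernel is zero.
\end{proof}

For the second filtration we fix a form $\al_h$ of $\B$, and we set $H=H_h$ and
$$Q=L(\B)/\al_hL(\B).$$
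For a flat $Z\subset H$ of $\B$ we define
\begin{equation}\label{eqN}
N_Z(\B)=\{\nu\in L(\B_Z)_0 \ :\ Z^\perp\nu\subset\al_hL(\B_Z)\},
\end{equation}
where the subscript $0$ denotes the part of weight $0$. For other subspaces $Z$ we set $N_Z(\B)=0$. The space $N_Z(\B)$ is a graded ideal in the finite dimensional algebra $L(\B_Z)_0$. Its image in $Q$ is killed by $Z^\perp$. It is also killed by $d(Z^\perp)$, because $d\al_e=\al_e\om_e$.

Let $Q^s\subset Q$ be the ideal generated by the images of the $N_Z(\B)$ with $\codim Z\ge s$. Since $N_H(\B)=K\oplus K\om_h$, we have
$$Q=Q^1\supset Q^2\supset\dots\supset Q^{n+1}=0.$$

\begin{lem}\label{lem3}
The maps $\nu\otimes\eta|_Z\mapsto\nu\eta$, for $\eta\in L(\B\setminus\B_Z)$, give an isomorphism
$$\bigoplus_{Z\subset H,\ \codim Z=s}N_Z(\B)\otimes L(\B^Z)\ \simeq\ Q^s/Q^{s+1}.$$
\end{lem}

\begin{proof}
By Lemma \ref{lem1} (1), the kernel of the restriction $L(\B\setminus\B_Z)\to L(\B^Z)$ is generated by $Z^\perp$, $d(Z^\perp)$ and the $\partial\om_J$, with $J$ a circuit of $\B^Z$. For such a circuit there is a form $\mu=\sum_{e\in J}\kappa_e\al_e\in Z^\perp$ with all $\kappa_e\ne0$. Let
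$$Z'=Z\cap\bigcap_{e\in J}H_e,$$
which is a flat strictly contained in $Z$. The space $(Z')^\perp$ is spanned by $Z^\perp$ and the $\al_e$, $e\in J$. Therefore \eqref{eqJ} gives $N_Z(\B)\,\partial\om_J\subset N_{Z'}(\B)$, and our map is well defined. It is surjective because $N_Z(\B)$ is an ideal in $L(\B_Z)_0$ and $L(\B)=L(\B_Z)_0\cdot L(\B\setminus\B_Z)$.

To prove injectivity, fix a flat $Z\subset H$ of codimension $s$ and invert $g_Z$. This kills $Q^{s+1}$ and the other summands. The summand indexed by $Z$ embeds in its localization $N_Z(\B)\otimes\Omega_Z[1/g_Z]$. By \eqref{eqLoc},
$$Q[1/g_Z]=\big((L(\B_Z)/\al_hL(\B_Z))\otimes\Omega_Z\big)[1/g_Z].$$
Now $N_Z(\B)$ injects into $L(\B_Z)/\al_hL(\B_Z)$, since $\al_hL(\B_Z)$ has only positive weights. We conclude as in Lemma \ref{lem2}.
\end{proof}

We now apply this to the complexes \eqref{eqL}. For a flat $Z$ of $\A$, let $E_Z$ be the set of the $e\in E$ with $\al_e\in Z^\perp$. For $c\in\Z^E$, let $c^Z$ be the restriction of $c$ to $E\setminus E_Z$. Thus $L(c^Z)$ is a complex of forms on $Z$, attached to the arrangement $\A^Z$. We denote the standard basis vectors of $\Z^E$ by ${\bf 1}_e$.

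\begin{prop}\label{prop1}
Let $c\in\Z^E$ with $c_h\ge1$. The complex $L(c-{\bf 1}_h)/L(c)$ has a finite filtration by subcomplexes, whose associated graded complex is
$$\bigoplus_{Z}N_Z(c)\otimes L(c^Z).$$
Here $Z$ runs through the flats of $\A$ contained in $H_h$, and the following hold.
\begin{enumerate}
\item $N_Z(c)$ is a finite dimensional complex which depends only on the restriction of $c$ to $E_Z$. It lies in degrees at most $\codim Z$ and in the single weight
$$\delta=\sum_{e\in E_Z}c_e-1.$$
\item If $\delta\ne0$ in $K$, then $N_Z(c)$ is acyclic.
\item Let $c_e=0$ and $\tilde c=c-b{\bf 1}_e$ with $b\ge1$. Then the natural map
$$L(c-{\bf 1}_h)/L(c)\to L(\tilde c-{\bf 1}_h)/L(\tilde c)$$
respects the filtrations. On the summand indexed by $Z$ it induces zero if $e\in E_Z$. If $e\notin E_Z$, it induces the identity of $N_Z(c)$ tensored with the inclusion $L(c^Z)\subset L(\tilde c^Z)$.
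\end{enumerate}
\end{prop}

\begin{proof}
Set $\B=\A(c)$ and $c'=c-{\bf 1}_h$. Division by $\prod_e\al_e^{c'_e}$ identifies $L(c')/L(c)$ with the subspace
$$Q'=L(\A(c'))/\al_hL(\B)\subset Q.$$
It turns $d$ into $\nabla=d+\sum_ec'_e\om_e\wedge$.

We have $Q'=Q$, except when $c_h=1$ and $\al_h$ is not proportional to any other form of $\B$. In this exceptional case, $Q'$ is the kernel of the map $Q\to L(\B^H)$ induced by $\res$, by Lemma \ref{lem1} (2). This map vanishes on $Q^2$, since $g_H$ kills $Q^2$ and acts injectively on $L(\B^H)$. Hence $Q^2\subset Q'$, and $Q'/Q^2$ corresponds to $K\otimes L(\B^H)$ under Lemma \ref{lem3}.

We filter $Q'$ by its intersections with the $Q^s$. We take $N_Z(c)=N_Z(\B)$, with the weight shifted to $\delta$, except that $N_H(c)=K$ in the exceptional case. Write $\sum_ec'_e\om_e=\om'+\om''$, where $\om'$ collects the terms with $e\in E_Z$. For $\nu\in N_Z(\B)$ and $\eta\in L(\B\setminus\B_Z)$ we have $d\nu=0$, and so
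$$\nabla(\nu\eta)=(\om'\nu)\eta+(-1)^{\deg\nu}\nu\,(d\eta+\om''\eta).$$
Thus the $Q^s$ are subcomplexes. Lemma \ref{lem3} gives the asserted graded complex, the differential of $N_Z(c)$ being multiplication by $\om'$. For the exceptional summand one has $\om'=0$ and $\delta=0$. Claim (1) follows.

To prove (2), let $\iota$ be the contraction with the Euler field of $V/Z$. It preserves $L(\B_Z)$ and the weight, it commutes with multiplication by polynomials, and $\iota(\om_e)=1$. So it preserves $N_Z(\B)$, by \eqref{eqN}. The identity
$$\iota(\om'\nu)+\om'\iota(\nu)=\delta\nu$$
then proves the claim.

The map in (3) is induced by $\eta\mapsto\al_e^b\eta$, from $L(\B)$ to $L(\tilde\B)$, where $\tilde\B=\A(\tilde c)$. We have $N_Z(\B)\subset N_Z(\tilde\B)$, with equality if $e\notin E_Z$. If $e\in E_Z$, then $\al_eN_Z(\tilde\B)\subset\al_hL(\tilde\B)$. This proves (3).
\end{proof}

\section{The proof of Theorem \ref{thmV}}

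For a bounded complex $C$ of vector spaces graded by weight, we set
$$\rho(C)=\sup\{\lambda m-i\ :\ H_i(C)_m\ne0\}.$$
If $C$ has a finite filtration, then $\rho(C)$ is at most the largest value of $\rho$ on the graded pieces. For a subcomplex $C\subset C'$, the long exact sequence gives
\begin{equation}\label{eqR}
\rho(C)\le\max\{\rho(C'),\ \rho(C'/C)+1\}.
\end{equation}
We have to show that $\rho(C({\bf a}))\le\beta$ and $\rho(C({\bf 0})/C({\bf a}))\le\beta-1$. We fix $\lambda$ and $b$ and argue by induction on $\sum_ea_e$, for all arrangements at once.

\subsection{The case ${\bf a}={\bf 0}$}
Only claim (1) needs a proof. We filter $C({\bf 0})$ by the degree of forms, so that only the maps of the cube remain. Once the factors $\prod\al_e^{-b}$ are divided out, these maps are multiplications by the $\al_e^b$. They respect the filtrations $W_s$, so we may pass to the graded pieces given by Lemma \ref{lem2}.

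Fix a flat $Z$. Set $z=\dim Z$, $E_Z^-=E^-\cap E_Z$ and $F=E^-\setminus E_Z$. On the summands indexed by $Z$, the maps in the directions $e\in E^-_Z$ are zero. Hence we obtain a direct sum of shifted copies of the Koszul complex of the sequence $(\al_e^b)_{e\in F}$ on the polynomial ring $K[Z]$. Each copy is labelled by a subset $I\subset E_Z^-$, a basis element of the corresponding space $O_Z$, and a constant form on $Z$. The last of these has weight at most $z$.

The forms $\al_e$, $e\in F$, span $Z^*$, so we can choose a basis among them. Their $b$-th powers form a regular sequence, and the quotient of $K[Z]$ by it has top weight $(b-1)z$. The Koszul complex is quasi-isomorphic to the Koszul complex of the other $|F|-z$ elements on this quotient. Its $j$-th homology is therefore zero for $j>|F|-z$, and it has weights at most $(b-1)z+bj$.

We now restore the shifts. A nonzero homology class has homological degree $i\ge j+|I|$, and its weight satisfies
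$$m\le z+(b-1)z+bj-b|F|-b|E_Z^-\setminus I|=b\big(z+j+|I|-|E^-|\big).$$
The right hand side is at most $0$, because $j\le|F|-z$. As $\lambda b\ge1$, we get
$$\lambda m\le m/b\le z+j+|I|-|E^-|\le n+i-|E^-|.$$
Hence $\rho(C({\bf 0}))\le n-|E^-|\le\beta$.

\subsection{The induction step}
Choose $h\in E^+$ with $a_h\ge1$ and set ${\bf a}'={\bf a}-{\bf 1}_h$. We claim that
\begin{equation}\label{eqS}
\rho\big(C({\bf a}')/C({\bf a})\big)\le\beta-1.
\end{equation}
Together with the induction hypothesis for ${\bf a}'$, this gives claim (2) at once, and it gives claim (1) by \eqref{eqR}.

We apply Proposition \ref{prop1} to every summand in \eqref{eqC}. By part (3) of that proposition, we obtain a filtration of $C({\bf a}')/C({\bf a})$. Up to the signs of the differentials, its graded complex is
\begin{equation}\label{eqG}
\bigoplus_{Z\subset H_h}\ \bigoplus_{I\subset E_Z^-}N_Z(c(I))\otimes C^Z.
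\end{equation}
Here $C^Z$ is the complex \eqref{eqC} for the arrangement $\A^Z$, with the partition and the exponents inherited from $\A$. An element of degree $q$ in $N_Z(c(I))$ is placed in homological degree
$$\codim Z-q+|I|\ge|I|.$$

Fix $Z$ and $I$. Set $s=\codim Z$ and $E_Z^+=E^+\cap E_Z$. The restrictions of the forms indexed by $E^-\setminus E_Z$ span $Z^*$. Since $h\in E_Z$, the induction hypothesis applies to $C^Z$. The restrictions of the forms indexed by $E^+\setminus E_Z$ have rank at least $\rank E^+-s$. Therefore
\begin{equation}\label{eqZ}
\begin{aligned}
\rho(C^Z)&\le(n-s)-|E^-\setminus E_Z|+|E^+\setminus E_Z|-(\rank E^+-s)\\
&=\beta+|E_Z^-|-|E_Z^+|.
\end{aligned}
\end{equation}

The complex $N_Z(c(I))$ has weight
$$\delta=\sum_{e\in E_Z^+}a_e-1-b\,|E_Z^-\setminus I|.$$
By \eqref{eqH1} we have the strict inequality
$$\lambda\delta<|E_Z^+|-|E_Z^-\setminus I|.$$
Suppose that $N_Z(c(I))$ is not acyclic. Then $\delta=0$ in $K$ by Proposition \ref{prop1} (2), and so $\lambda\delta$ is an integer by \eqref{eqH2}. It follows that
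\begin{equation}\label{eqI}
\rho\big(N_Z(c(I))\big)\le\lambda\delta-|I|\le|E_Z^+|-|E_Z^-|-1.
\end{equation}
By the K\"unneth formula, \eqref{eqZ} and \eqref{eqI} show that $\rho\le\beta-1$ for every summand in \eqref{eqG}. This proves \eqref{eqS}, and hence Theorem \ref{thmV}. \qed

\section{The proofs of Theorems \ref{thmF} and \ref{thmC} and of Corollary \ref{corP}}

\subsection{Proof of Theorem \ref{thmF}}
Take $V=K^n$. Let $E^+$ index the forms $\ell_1,\dots,\ell_n$, and let $E^-$ index the coordinates $x_1,\dots,x_n$. Set $a_e=a$ for all $e\in E^+$. We choose $\lambda=r/p$ in characteristic $p$, and $\lambda=1/b$ in characteristic $0$. Then \eqref{eqH1} and \eqref{eqH2} hold, and $\beta=0$ because $M$ is invertible. By Theorem \ref{thmV} (2) we have $H_0(C({\bf 0})/C({\bf a}))_0=0$. Hence the map
\begin{equation}\label{eqO}
H_0(C({\bf a}))_0\to H_0(C({\bf 0}))_0
\end{equation}
is surjective.

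Write $S=K[x_1,\dots,x_n]$, $\pi=x_1\cdots x_n$ and $dx=dx_1\cdots dx_n$. The term of homological degree $0$ in $C({\bf 0})$ is $\pi^{-b-1}S\,dx$. Let $R$ be the linear functional on it which takes the coefficient of $dx/\pi$. It vanishes on the differentials of forms with Laurent polynomial coefficients. It also vanishes on the $n$-forms in each $L(c(\{e\}))$, since these have no pole along one of the coordinate hyperplanes. So $R$ vanishes on all boundaries, and it induces a nonzero functional on $H_0(C({\bf 0}))_0$.

Since \eqref{eqO} is surjective, $R$ is nonzero on some $n$-form in $f^a\pi^{-b}L(\A)$. Every $n$-form in $L(\A)$ lies in $(f\pi)^{-1}S\,dx$. Thus there is a polynomial $g\in S$ such that
$$R\big(gf^{a-1}\pi^{-b-1}dx\big)\ne0.$$
This says that the monomial $\pi^b$ occurs in $gf^{a-1}$. Hence $f^{a-1}$ does not belong to the ideal $(x_1^{b+1},\dots,x_n^{b+1})$. \qed

\subsection{Proof of Theorem \ref{thmC}}
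We follow the method of \cite{AT} and use the Combinatorial Nullstellensatz \cite[Theorem 1.2]{Al}. It states that if a polynomial $P$ contains a monomial $\prod_i x_i^{t_i}$ of degree $\deg P$, and if $|X_i|>t_i$ for all $i$, then $P$ does not vanish identically on $X_1\times\dots\times X_n$.

Let $a,b,r$ be positive integers with $a\le p/r\le b$. Consider lists with $|X_i|\ge b+1$ and $|Y_i|=p-a+1$. The part of top degree of
$$P=\prod_{i=1}^n\ \prod_{y\in\F_p\setminus Y_i}(\ell_i-y)$$
is $f^{a-1}$. By Theorem \ref{thmF} there is a point $x\in X_1\times\dots\times X_n$ with $P(x)\ne0$. So we have shown that
\begin{equation}\label{eqCh}
M\text{ is }(b+1,\,p-a+1)\text{-choosable whenever } a\le p/r\le b.
\end{equation}

For (1) we take $a=k+1$ and $b=\lceil p/r\rceil=k+1+\lceil t/r\rceil$. If $p\ge k(k+1)$, then $r\ge k\ge t$, and (2) follows.

For (3) we may assume that $u\le v\le p$, after replacing $M$ by $M^{-1}$ if necessary. Set $a=p-v+1$ and $b=u-1$. Then $b-a\ge p/6$ and $a+b\le p$. In particular $r=\lfloor p/a\rfloor\ge2$, and
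$$a\le\frac pr=\frac p{r+1}+\frac p{r(r+1)}<a+\frac p6\le b.$$
We conclude by \eqref{eqCh}. \qed

\subsection{Proof of Corollary \ref{corP}}
Let $t_1+\dots+t_n=n$, and form a square matrix by taking the $j$-th column of $M$ exactly $t_j$ times. Its permanent is $t_1!\cdots t_n!$ times the coefficient of $\prod_jx_j^{t_j}$ in $f$.

Suppose first that $K$ has characteristic $0$ or $p\ge5$. Then Theorem \ref{thmF} applies with $a=2$ and $b=3$, where $r=(p-1)/2$ in the second case. It gives a monomial of $f$ with all $t_j\le3$, and the factorials are nonzero in $K$.

If $p=2$ or $p=3$, then $(x_1^p,\dots,x_n^p)=(\ell_1^p,\dots,\ell_n^p)$, and this ideal does not contain $f$. So $f$ has a monomial with all $t_j<p$, and we conclude in the same way. \qed

\begin{ex}\label{ex1}
Let $p$ be odd, $n=2$, $\ell_1=x_1+x_2$ and $\ell_2=x_1-x_2$. For odd $k$ we have
$$f^k=(x_1^2-x_2^2)^k\in(x_1^{k+1},x_2^{k+1}).$$
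Theorem \ref{thmF} shows, for every $n$ and every invertible matrix, that $f^k\notin(x_1^{k+3},\dots,x_n^{k+3})$ when $p\ge k(k+1)$. So the exponent $k+3$ can be lowered by at most one. For $k=1$, the lists $X_i=\{1,-1\}$ and $Y_i=\F_p\setminus\{0\}$ show that this matrix is not $(2,p-1)$-choosable. Hence, for $p\ge 5$, the least $u$ such that all invertible matrices over $\F_p$ are $(u,p-1)$-choosable is $3$ or $4$.
\end{ex}

\begin{ex}\label{ex2}
To obtain Conjecture \ref{conjD} itself from our argument, one would need Theorem \ref{thmV} with $a_e=b$ and $\lambda=1/b$. Then \eqref{eqH2} fails for $1<b<p$, and the theorem is false without it.

Indeed, let $p$ be odd, $n=1$ and $a_e=b=2$. Let $E^+$ index $(p+1)/2$ copies of the coordinate $x$, and let $E^-$ index one more copy. Then $\beta=(p-1)/2$, and $C({\bf a})$ is the total complex of the inclusion
$$x^{p+1}L(\A)\subset x^{p-1}L(\A).$$
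Since $d(x^p)=0$, the form $x^{p-1}dx$ gives a nonzero class in $H_0(C({\bf a}))_p$. For this class $\lambda m-i=p/2>\beta$.
\end{ex}

\end{document}
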